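\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}
\newtheorem{remark}[subsection]{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}

\begin{document}

\title[Spines of the discrete torus]{Pl\"unnecke's Inequality, Signed Cubes and Spines of the Discrete Torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bollob\'as, Kindler, Leader and O'Donnell asked how many vertices must be removed from the torus $(\Z/m\Z)^d$, with its nearest-neighbour edges, in order to destroy every topologically nontrivial cycle. Alon and Klartag showed that $O(\sqrt d\,m^{d-1})$ vertices suffice.

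We prove that the answer is $m^{d-1}\min(m,\log 2d)$, up to absolute constant factors, for all $m\geq 3$ and $d\geq 1$. When $m=o(\log d)$ it is asymptotic to $\frac12 m^d$.
\end{abstract}

\maketitle

\section{Introduction}

A $d$-dimensional torus can be cut open into a box along $d$ coordinate hyperplanes. This paper is about how much more cheaply one can cut when $d$ is large, the torus being discrete and the cost being the number of vertices removed.

\begin{definition}[Spines]
Let $3\leq m_1\leq\dots\leq m_d$ be integers. We regard both $\Z^d$ and the \emph{discrete torus}
\[ G=\Z/m_1\Z\times\dots\times\Z/m_d\Z \]
as graphs, joining $x$ to $x\pm e_i$ for each standard basis vector $e_i$. Every cycle in $G$ lifts to a walk in $\Z^d$, and the cycle is \emph{nontrivial} if the two ends of this walk are different. A \emph{spine} is a set $S\subseteq G$ which meets every nontrivial cycle. We write $s(G)$ for the least density $|S|/|G|$ of a spine, and $s(m,d)$ for $s(G)$ when all the $m_i$ are equal to $m$.
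\end{definition}

The lines in direction $e_1$ are disjoint nontrivial cycles, and the coordinate hyperplanes together form a spine. Thus
\begin{equation}\label{trivial} 1/m\leq s(m,d)\leq d/m. \end{equation}

The problem of estimating $s(m,d)$ was taken up by Bollob\'as, Kindler, Leader and O'Donnell \cite{bklo}. They also considered the denser graph in which points at $\ell^\infty$-distance $1$ are adjacent. For that graph, sharpening a result of Saks, Samorodnitsky and Zosin \cite{ssz}, they proved that the coordinate hyperplanes are exactly optimal; Alon and Feldheim \cite{af} later derived this from the Brunn--Minkowski inequality. For the nearest-neighbour graph, on the other hand, the authors of \cite{bklo} found spines of density $O(d^{\log_2(3/2)}/m)$.

The best upper bound of which we are aware is the following. It grew out of Raz's counterexample to strong parallel repetition \cite{raz} and the foams of Kindler, O'Donnell, Rao and Wigderson \cite{korw}.

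\begin{proposition}[Alon--Klartag \cite{ak}]
We have $s(m,d)=O(\sqrt d/m)$.
\end{proposition}

We know of no earlier lower bound exceeding a constant multiple of $1/m$. For continuous spines, measured by Euclidean surface area, the isoperimetric inequality shows that $\sqrt d$ is the correct order of growth, and one might expect the same here. There is, however, a discrete phenomenon which any lower bound has to respect.

\begin{example}\label{parity}
Identify $(\Z/m\Z)^d$ with $\{0,\dots,m-1\}^d$ and delete the points with odd coordinate sum. These make up at most half of the torus. A nontrivial cycle must use an edge along which some coordinate moves between $0$ and $1$, and one end of that edge has been deleted. Hence $s(m,d)\leq \frac12$, however large $d$ may be.
\end{example}

Our main result shows that the true dependence on the dimension is logarithmic, until the point at which Example \ref{parity} takes over. All logarithms are natural.

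\begin{theorem}\label{main}
For all $m\geq3$ and $d\geq1$ we have
\begin{equation}\label{lower} s(m,d)\geq \tfrac12\big(1-(2d+1)^{-1/m}\big). \end{equation}
As $d\to\infty$ we have, uniformly in $m\geq 3$,
\begin{equation}\label{upper} s(m,d)\leq \big(\tfrac12+o(1)\big)\big(1-d^{-3/m}\big). \end{equation}
In particular there are absolute constants $c,C>0$ such that, for all $m\geq 3$ and $d\geq 1$,
\begin{equation}\label{order}
c\min\Big(1,\frac{\log 2d}{m}\Big)\leq s(m,d)\leq C\min\Big(1,\frac{\log 2d}{m}\Big).
\end{equation}
\end{theorem}

\begin{remark}
If $m=o(\log d)$ then the theorem gives $s(m,d)=\frac12-o(1)$, so that Example \ref{parity} is asymptotically optimal. If instead $d\to\infty$ and $m/\log d\to\infty$, it gives
\[ \big(\tfrac12-o(1)\big)\log d\leq m\,s(m,d)\leq\big(\tfrac32+o(1)\big)\log d. \]
We have not determined the leading constant in this second range.
\end{remark}

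\begin{remark}
Every nontrivial cycle has at least $m$ vertices, so placing weight $1/m$ on each vertex gives a fractional spine. Consequently no packing of cycles, even a fractional one, can improve on the lower bound in \eqref{trivial}. We look instead at the pieces into which a spine cuts $\Z^d$. A sumset inequality shows that each piece has a large boundary, and an argument from linear algebra limits the extent to which different pieces can share their boundaries.
\end{remark}

\section{Two expansion estimates}

Put $B:=\{0,\pm e_1,\dots,\pm e_d\}$. For a finite set $W\subseteq\Z^d$, the sumset $W+B$ consists of $W$ and its neighbours, and we write $\partial W:=(W+B)\setminus W$. We shall use the following form of Pl\"unnecke's inequality \cite{plun}; a short proof may be found in \cite{petridis}.

\begin{proposition}[Pl\"unnecke]\label{plunnecke}
Let $X,Y$ be finite non-empty subsets of an abelian group with $|X+Y|\leq K|X|$, and let $h\geq1$ be an integer. Then some non-empty $X'\subseteq X$ satisfies $|X'+hY|\leq K^h|X'|$, where $hY$ is the $h$-fold sumset of $Y$.
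\end{proposition}

To bound $K$ from below, it is therefore enough to find inside $hY$ a configuration which expands every subset of $X$. This device is used with a cube in \cite[Proposition 4.1]{gt}. Here we use a dilate of $B$.

\begin{lemma}[Expansion of one piece]\label{one}
Suppose that $X\subseteq\Z^d$ projects injectively to $G$. Then $|X+B|\geq\kappa(G)|X|$, where
\[ \kappa(G):=\max_{1\leq j\leq d}(2j+1)^{1/m_j}. \]
\end{lemma}

\begin{proof}
We may assume that $X$ is non-empty. Fix $j$, put $K:=|X+B|/|X|$, and take $X'$ from Proposition \ref{plunnecke} with $Y=B$ and $h=m_j$. The sumset $m_jB$ contains the $2j+1$ points $0,\pm m_1e_1,\dots,\pm m_je_j$. All of them project to zero in $G$, so the corresponding translates of $X'$ are disjoint. Hence $(2j+1)|X'|\leq K^{m_j}|X'|$.
\end{proof}

One cannot simply sum this estimate over the pieces, since a single vertex may lie in the boundary of $2d$ of them. The next result removes this loss.

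\begin{theorem}[Expansion of many pieces]\label{many}
Let $W_1,\dots,W_r\subseteq\Z^d$ be disjoint finite sets, no two of which are joined by an edge, and put $T:=\bigcup_j\partial W_j$. Let $\kappa\geq1$, and suppose that $|X+B|\geq\kappa|X|$ whenever $X$ is a subset of one of the $W_j$. Then
\[ |T|\geq\frac{\kappa-1}{\kappa+1}\sum_{j=1}^r|W_j|. \]
\end{theorem}

\begin{example}
The constant is asymptotically sharp at both ends of the range. For many intervals of $n$ points in $\Z$, separated by single points, we may take $\kappa=1+2/n$. The constant is then $1/(n+1)$, and the true ratio is close to $1/n$. For the points of even coordinate sum in a large box, regarded as singletons, we may take $\kappa=2d+1$. The constant is then $d/(d+1)$, and the true ratio is close to $1$.
\end{example}

The proof of Theorem \ref{many} is based on matching each piece to its boundary.

\begin{definition}[Greedy matchings]
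Let $\omega\in\{0,1\}^d$. Call the edge $\{x,x+e_i\}$ \emph{open} if $x_i\equiv\omega_i\pmod2$. Thus the open edges in any one direction form a perfect matching of $\Z^d$. For a finite set $W$ we build a matching $M_\omega(W)$ in $d$ stages, starting from the empty matching. At stage $i$ we add every open edge in direction $e_i$ which joins $W$ to $\partial W$ and has neither end matched at an earlier stage.
\end{definition}

A vertex of $T$ may be used by the matchings of many different pieces. Nonetheless their total size is no greater than if they were disjoint. To prove this we use a weighted form of the signed adjacency matrix of the cube from Huang's proof of the sensitivity conjecture \cite{huang}; such weights also appear in \cite{mathews}.

\begin{lemma}\label{rank}
Let $W_1,\dots,W_r$ and $T$ be as in Theorem \ref{many}. Then for every $\omega$ we have
\[ \sum_{j=1}^r|M_\omega(W_j)|\leq|T|. \]
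\end{lemma}

\begin{proof}
Write $\tau_ix$ for the other end of the open edge at $x$ in direction $e_i$. The maps $\tau_1,\dots,\tau_d$ are commuting involutions. Put $\epsilon_i(x):=(-1)^{x_1+\dots+x_{i-1}}$. Given real parameters $t_1,\dots,t_d$, define a matrix $A$ indexed by $\Z^d\times\Z^d$ by
\[ A(x,\tau_ix):=t_i\epsilon_i(x), \]
all other entries being zero.

The rows of $A$ are pairwise orthogonal. Indeed the rows indexed by distinct points $x,y$ have disjoint supports unless $y=\tau_i\tau_kx$ for some $i<k$. In that case the supports meet in the two points $\tau_ix=\tau_ky$ and $\tau_kx=\tau_iy$, and the inner product is
\[ t_it_k\big(\epsilon_i(x)\epsilon_k(y)+\epsilon_k(x)\epsilon_i(y)\big). \]
This vanishes, because $\epsilon_i(y)=\epsilon_i(x)$ and $\epsilon_k(y)=-\epsilon_k(x)$.

If $x$ and $y$ lie in different pieces then all their common neighbours lie in $T$, since no edge joins two pieces. The two rows therefore remain orthogonal when restricted to $T$. Thus the row spaces of the submatrices $A[W_j,T]$ are mutually orthogonal subspaces of $\R^T$, and so
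\begin{equation}\label{ranksum} \sum_j\operatorname{rank}A[W_j,T]\leq|T|. \end{equation}

Now fix $j$ and write $M:=M_\omega(W_j)$. Let $U\subseteq W_j$ and $V\subseteq\partial W_j$ be the sets of ends of its edges, and let $n_i$ be the number of its edges in direction $e_i$. We claim that $M$ is the only perfect matching between $U$ and $V$ which consists of open edges and has $n_i$ edges in direction $e_i$ for each $i$. Let $M'$ be such a matching, and suppose inductively that it agrees with $M$ in directions $e_1,\dots,e_{i-1}$. Each edge of $M'$ in direction $e_i$ then had both ends free at the start of stage $i$, and so was added to $M$. The two matchings have equally many edges in this direction, so they agree in it. This proves the claim.

It follows that $t_1^{n_1}\cdots t_d^{n_d}$ has coefficient $\pm1$ in $\det A[U,V]$, which is therefore a non-zero polynomial. Choose the $t_i$ so that none of these $r$ polynomials vanishes. Then $\operatorname{rank}A[W_j,T]\geq|M_\omega(W_j)|$ for every $j$, and the lemma follows from \eqref{ranksum}.
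\end{proof}

\begin{proof}[Proof of Theorem \ref{many}]
Choose $\omega$ uniformly at random. Fix a piece $W$, let $\mu$ be the expected size of $M_\omega(W)$, and let $p(x)$ be the probability that $x$ is an end of an edge of $M_\omega(W)$. Then
\begin{equation}\label{balanced} \sum_{u\in W}p(u)=\sum_{v\in\partial W}p(v)=\mu. \end{equation}
We claim that
\begin{equation}\label{cover} p(u)+p(v)\geq1 \end{equation}
whenever $u\in W$ and $v\in\partial W$ are adjacent. Suppose that the edge $uv$ has direction $e_i$, and condition on $\omega_1,\dots,\omega_{i-1}$. These determine the first $i-1$ stages. If $u$ or $v$ has been matched by then, at least one of the two is matched at the end. If not, then with probability $\frac12$ the edge is open, and both are matched at stage $i$. In either case the conditional expectation of the number of matched ends is at least $1$, which gives \eqref{cover}.

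For $0<\theta<1$ put $X_\theta:=\{u\in W:p(u)<\theta\}$. By \eqref{cover}, every neighbour $v$ of $X_\theta$ outside $W$ has $p(v)>1-\theta$. Hence
\[ \kappa|X_\theta|\leq|X_\theta+B|\leq|W|+|\{v\in\partial W:p(v)>1-\theta\}|. \]
Integrating over $\theta$ and using \eqref{balanced}, we obtain $\kappa(|W|-\mu)\leq|W|+\mu$, that is,
\[ \mu\geq\frac{\kappa-1}{\kappa+1}|W|. \]
By Lemma \ref{rank}, the values of $\mu$ for the various pieces have sum at most $|T|$.
\end{proof}

Combining the two estimates gives our lower bound for spines.

\begin{corollary}\label{lowercor}
For every discrete torus $G$ we have $s(G)\geq\frac12\big(1-\kappa(G)^{-1}\big)$.
\end{corollary}

\begin{proof}
Let $S$ be a spine and let $\tilde S$ be its preimage in $\Z^d$. Each component of $\Z^d\setminus\tilde S$ projects injectively to $G$. For otherwise we could take a shortest path in $\Z^d\setminus\tilde S$ joining two distinct points with the same projection, and this would project to a nontrivial cycle avoiding $S$. In particular each component has at most $|G|$ points, and Lemma \ref{one} applies to all of its subsets.

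Apply Theorem \ref{many}, with $\kappa=\kappa(G)$, to the components which meet the box $\prod_i\{0,\dots,nm_i-1\}$. Together they contain at least $n^d(|G|-|S|)$ points. Their boundaries lie in $\tilde S$ and within distance $|G|$ of the box, so that $|T|\leq(n+2|G|)^d|S|$. Letting $n\to\infty$, we get
\[ |S|\geq\frac{\kappa-1}{\kappa+1}\big(|G|-|S|\big), \]
and this rearranges to the stated bound.
\end{proof}

\section{A random spine}

We now construct small spines. Each vertex will receive a label naming a way of cutting the torus into a box. We delete those vertices which lie on their own cut, together with enough others to separate different labels.

The labels are chosen by competing exponential clocks, as in the partitioning algorithms of Buchbinder, Naor and Schwartz \cite{bns} and of Miller, Peng and Xu \cite{mpx}. The idea of discarding vertices at which the contest is close is used by Elkin and Neiman \cite{en}. What matters for us is the choice of rates, which decay exponentially away from three arcs in each coordinate.

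\begin{proposition}\label{random}
Let $G$ be a discrete torus, and suppose that some set of vertices of density $\gamma$ meets every edge of $G$. Put $L_i:=\lfloor m_i/3\rfloor$. Then for every $\sigma>0$ we have
\[ s(G)\leq\gamma(1+q)(1-e^{-\sigma})+3\sum_{i=1}^d\frac{e^{-\sigma L_i}}{m_i},
\qquad\text{where } q:=9\sum_{i=1}^de^{-\sigma L_i}. \]
\end{proposition}

\begin{proof}
For each $i$ choose three points $z_{i,1},z_{i,2},z_{i,3}$ which divide the cycle $\Z/m_i\Z$ into arcs of at least $L_i$ edges each. Let $I_{i,j}$ be the arc opposite $z_{i,j}$, including its ends, and let $\ell_{i,j}(t)$ be the distance in the cycle from $t$ to $I_{i,j}$. Then
\begin{equation}\label{far} \ell_{i,j}(z_{i,j})\geq L_i. \end{equation}
Moreover, if $\{j,k,l\}=\{1,2,3\}$ then
\begin{equation}\label{opposite} \ell_{i,k}(t)+\ell_{i,l}(t)\geq L_i\qquad\text{for all }t\in I_{i,j}. \end{equation}
Indeed, if $t$ divides $I_{i,j}$ into parts of lengths $\alpha$ and $\beta$, then the two distances are, in some order, at least $\min(\alpha,L_i)$ and $\min(\beta,L_i)$, while $\alpha+\beta\geq L_i$.

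A \emph{label} is an element $a\in\{1,2,3\}^d$. Take independent exponential random variables $E_a$ of mean $1$, one for each label, and for $x\in G$ put
\[ F_a(x):=\log E_a+\sigma\sum_{i=1}^d\ell_{i,a_i}(x_i). \]
Let $a(x)$ be the label minimising $F_a(x)$; almost surely there are no ties. Recall that, among independent exponential variables, each is the smallest with probability proportional to its rate. Since $e^{F_a(x)}$ is exponential with rate $\prod_ie^{-\sigma\ell_{i,a_i}(x_i)}$, the law $\pi_x$ of $a(x)$ is a product measure, and
\begin{equation}\label{marginal}
\pi_x\{a:a_i=j\}=\frac{e^{-\sigma\ell_{i,j}(x_i)}}{\sum_{k=1}^3e^{-\sigma\ell_{i,k}(x_i)}}\leq e^{-\sigma\ell_{i,j}(x_i)}.
\end{equation}
Here the denominator is at least $1$ because $x_i$ lies in one of the arcs.

For two labels $a,b$, possibly equal, define
\[ \theta_x(a,b):=\begin{cases}2\sigma&\text{if }\ell_{i,a_i}(x_i)+\ell_{i,b_i}(x_i)\geq L_i\text{ for some }i,\\ \sigma&\text{otherwise.}\end{cases} \]
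When $x$ is replaced by a neighbour $y$, the difference $F_b-F_a$ changes by at most $\theta_x(a,b)$. To see this, suppose that $y=x\pm e_i$, and let $I_{i,j}$ be the arc containing the edge $x_iy_i$. Along this edge $\ell_{i,j}$ vanishes, and the other two distances change by at most $1$. The change in $F_b-F_a$ is thus at most $\sigma$ unless $a_i,b_i,j$ are all different. In that case it is at most $2\sigma$, and $\theta_x(a,b)=2\sigma$ by \eqref{opposite}.

Call $x$ \emph{safe} if, with $a=a(x)$, we have $F_b(x)-F_a(x)>\theta_x(a,b)$ for every $b\neq a$. By what we have just shown, a safe vertex has the same label as all of its neighbours.

Let $\Gamma$ be a uniformly random translate, independent of the $E_a$, of the given set of density $\gamma$. Let $S$ consist of
\begin{enumerate}
\item[(i)] the vertices of $\Gamma$ which are not safe, and
\item[(ii)] the vertices $x$ such that $x_i=z_{i,a_i(x)}$ for some $i$.
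\end{enumerate}
Every edge of $G\setminus S$ has an end in $\Gamma$, and that end is safe. So the label takes a constant value $a$ on any cycle in $G\setminus S$. By (ii) the $i$th coordinate never takes the value $z_{i,a_i}$ on this cycle. On the lift it is therefore confined to an interval of $m_i-1$ integers, and cannot change by a non-zero multiple of $m_i$. Thus the cycle is trivial, and $S$ is a spine.

It remains to estimate the expected size of $S$. Fix $x$ and drop it from the notation. Subtracting $\theta(a,b)$ from $F_b$ multiplies the rate of $e^{F_b}$ by $e^{\theta(a,b)}$. Hence the probability that $x$ is safe is
\[ \sum_a\frac{\pi(a)}{\pi(a)+\sum_{b\neq a}\pi(b)e^{\theta(a,b)}}
\geq\sum_a\frac{\pi(a)}{\sum_b\pi(b)e^{\theta(a,b)}}
\geq\Big(\sum_{a,b}\pi(a)\pi(b)e^{\theta(a,b)}\Big)^{-1}, \]
the last step being Jensen's inequality. If $a$ and $b$ are drawn independently from $\pi$, then $\theta(a,b)=2\sigma$ with probability at most $q$. This follows from \eqref{marginal}, on summing over $i$ and the nine possible pairs $(a_i,b_i)$. So $x$ is safe with probability at least
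\[ \frac{e^{-\sigma}}{1+q(e^\sigma-1)}\geq e^{-\sigma}-q(1-e^{-\sigma}), \]
and the expected density of the vertices in (i) is at most $\gamma(1+q)(1-e^{-\sigma})$.

Finally, the hyperplane $x_i=z_{i,j}$ has density $1/m_i$, and by \eqref{far} and \eqref{marginal} each of its points has $a_i(x)=j$ with probability at most $e^{-\sigma L_i}$. The expected density of the vertices in (ii) is therefore at most $3\sum_ie^{-\sigma L_i}/m_i$. Some outcome gives a spine no larger than the expectation.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $G=(\Z/m\Z)^d$. Then $\kappa(G)=(2d+1)^{1/m}$, so \eqref{lower} is a case of Corollary \ref{lowercor}.

We turn to \eqref{upper}, and assume that $d$ is large. If $m\leq\sqrt{\log d}$ then $d^{-3/m}=o(1)$, and Example \ref{parity} suffices. Suppose then that $m>\sqrt{\log d}$. The points whose coordinate sum, reduced to $\{0,\dots,m-1\}$, is even meet every edge. So we may apply Proposition \ref{random} with
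\[ \gamma=\frac{\lceil m/2\rceil}{m}=\tfrac12+o(1),\qquad
\sigma=\frac{\log(d\log d)}{\lfloor m/3\rfloor}=(1+\eta)\frac{3\log d}{m}, \]
where $0\leq\eta=o(1)$. We have $q=9/\log d$, and hence
\[ s(m,d)\leq\big(\tfrac12+o(1)\big)(1-e^{-\sigma})+\frac{3}{m\log d}. \]
By concavity $1-e^{-\sigma}\leq(1+\eta)(1-d^{-3/m})$. Also $1-d^{-3/m}\geq1-e^{-3/m}\geq1/m$, so the last term is $o(1-d^{-3/m})$. This proves \eqref{upper}.

Since
\begin{equation}\label{elementary} \tfrac12\min(1,y)\leq1-e^{-y}\leq\min(1,y)\qquad(y\geq0), \end{equation}
the lower bound in \eqref{order} follows from \eqref{lower}. The upper bound follows from \eqref{upper} when $d$ exceeds an absolute constant, and from \eqref{trivial} and Example \ref{parity} for the remaining values of $d$. \qed

\section{Tori with unequal sides}

The same two bounds give the order of magnitude of $s(G)$ for every discrete torus. Up to a constant, the cost of cutting $G$ is already forced by its $j$ shortest sides, for the least favourable choice of $j$.

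\begin{proposition}
Let $G$ be the discrete torus with sides $3\leq m_1\leq\dots\leq m_d$, and put
\[ \lambda:=\max_{1\leq j\leq d}\frac{\log(2j+1)}{m_j}. \]
Then $\frac14\min(1,\lambda)\leq s(G)\leq\min(1,23\lambda)$.
\end{proposition}

\begin{proof}
We have $\kappa(G)=e^\lambda$, so the lower bound follows from Corollary \ref{lowercor} and \eqref{elementary}. For the upper bound apply Proposition \ref{random} with $\gamma=1$ and $\sigma=15\lambda$. Since $L_i\geq m_i/5$ we have $e^{-\sigma L_i}\leq(2i+1)^{-3}$, and these numbers have sum less than $\frac1{18}$. Thus $q\leq\frac12$. As $1/m_i\leq\lambda$ for every $i$, we conclude that $s(G)\leq\frac32\cdot15\lambda+\frac16\lambda\leq23\lambda$.
\end{proof}

\begin{remark}
In particular, if $m_j\geq m_1\log(2j+1)$ for all $j\geq2$, then $G$ has a spine of density $O(1/m_1)$, whatever its dimension. All nontrivial cycles can then be destroyed for a bounded multiple of the cost of a single coordinate hyperplane.
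\end{remark}

\end{document}
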